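\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=(\roman*)}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sE}{\mathcal E}
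\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\D}{\mathrm D}
\newcommand{\K}{\mathrm K}
\newcommand{\Q}{\mathrm Q}
\newcommand{\W}{\mathrm W}
\renewcommand{\H}{\mathrm H}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\GWH}{\mathrm{GWH}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KQ}{\mathrm{KQ}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Cath}{\mathrm{Cat}^{\mathrm h}}
\newcommand{\Catp}{\mathrm{Cat}^{\mathrm p}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\sHom}{\mathcal{H}om}
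\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\hyp}{hyp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trf}{trf}
\newcommand{\xr}[1]{\xrightarrow{#1}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}
\setcounter{tocdepth}{1}

\title[Euler characteristics and Hodge forms]{Motivic Euler characteristics and Hodge forms over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A formula proposed by Serre expresses the motivic Euler characteristic of a smooth projective variety as the trace form on its Hodge cohomology. Levine and Raksit proved it over perfect fields of characteristic not two, and in part over regular $\Z[1/2]$-schemes. We prove it in hermitian K-theory for every smooth proper morphism to a quasi-compact quasi-separated scheme. We also prove a refinement without $\A^1$-invariance, and versions for transfers and for traces of endomorphisms. In particular the formula holds over every field, and in characteristic two it forces the Euler characteristic to be an integer. The proof rests on a duality theorem for the Poincar\'e category of perfect complexes on a smooth proper scheme.
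\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $B$ be a quasi-compact quasi-separated (qcqs) scheme and let $p:X\to B$ be smooth and proper. The suspension spectrum $X_+$ is dualizable in the motivic stable homotopy category $\SH(B)$ \cite{Ayoub,CD,Hoyois}. It therefore has an Euler characteristic in the sense of Dold-Puppe \cite{DP},
\[
\chi(X/B):=\tr(\id_{X_+})\in\End_{\SH(B)}(1_B).
\]
When $B$ is the spectrum of a field $k$, this endomorphism ring is the Grothendieck-Witt ring $\GW(k)$, by a theorem of Morel. Serre proposed that $\chi(X/k)$ is the class of the following form, which makes sense over any base.

\begin{construction}\label{con:intro}
Let $d$ be the relative dimension of $p$. The perfect complex
\[
\Hdg(X/B):=\bigoplus_j \mathrm Rp_*\Omega^j_{X/B}[j]
\]
is an algebra under the wedge product. Multiplying, projecting to the top summand and applying the trace map $\Tr:\mathrm Rp_*\Omega^d_{X/B}[d]\to\sO_B$ gives a nondegenerate form
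\[
\Sym^2\Hdg(X/B)\to\sO_B,
\]
the \emph{Hodge form}. The sign of $\Tr$ affects its class only for even $d$. In that case we use the sign for which $c_1(\sO(1))^d$ has trace $1$ on $\P^d$.
\end{construction}

Levine and Raksit proved Serre's formula for projective $X$ over a perfect field of characteristic not two, and left characteristic two open \cite[Theorem 1.3]{LR}. They also treated projective $X$ over a regular noetherian separated $\Z[1/2]$-scheme $B$ of finite dimension. There they obtained the formula in the Witt group $\W(B)$, and in $\GW(B)$ provided that $\GW(B)\to\K_0(B)\times\W(B)$ is injective \cite[Theorem 8.6]{LR}. This proviso fails already for $B=\P^1_\C$: the difference of the hyperbolic forms on $\sO(1)$ and $\sO$ lies in the kernel, but has nonzero second Stiefel-Whitney class.

Our purpose is to remove all of these hypotheses. The statement involves two motivic ring spectra. The first is the hermitian K-theory spectrum $\KQ\in\SH(B)$, constructed over any base by Calm\`es-Harpaz-Nardin \cite{CHN}. The second is the spectrum $\KO$ of Hoyois-Land \cite{HL}, which lives in the category $\MS(B)$ of non-$\A^1$-invariant motivic spectra \cite{AHI} and has $\A^1$-localization $\KQ$. The ring $\KO^{0,0}(B)$ is the Grothendieck-Witt ring $\GW_0(B)$ of perfect complexes with a nondegenerate form $\Sym^2P\to\sO_B$. For any affine $B$, this is the usual Grothendieck-Witt ring of symmetric bilinear forms on projective modules. We write $u$ for the unit map of either spectrum.

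\begin{theorem}\label{thm:introHodge}
Let $B$ be a qcqs scheme, possibly derived, and let $X$ be a smooth proper $B$-scheme.
\begin{enumerate}
\item We have $u(\chi(X/B))=[\Hdg(X/B)]$ in $\KQ^{0,0}(B)$.
\item Suppose that $X_+$ is dualizable in $\MS(B)$, so that it has an Euler characteristic $\chi^{\MS}(X/B)$ there. Then $u(\chi^{\MS}(X/B))=[\Hdg(X/B)]$ in $\GW_0(B)$.
\end{enumerate}
\end{theorem}

The assumption in (ii) serves only to define the left-hand side. It holds for projective $X$ by \cite[Theorem 1.1]{AHI2}; for proper $X$ compare the recent preprint \cite[Corollary 4.34]{Six}, which we do not use. Part (ii) detects information that is lost in $\SH(B)$ (Example~\ref{ex:Z8}). On the other hand, one cannot do without the map $u$: over a general base, the Hodge form does not determine $\chi(X/B)$ itself (Example~\ref{ex:Burnside}). Over a field it does.

\begin{corollary}\label{cor:introField}
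Let $k$ be any field and let $X$ be a smooth proper $k$-scheme. Then $\chi(X/k)=[\Hdg(X/k)]$ in $\GW(k)$.
\end{corollary}

In characteristic two the content of this statement lies in the imperfect fields, as $\GW(k)=\Z$ for perfect $k$. Although $\GW(k)$ is large for imperfect $k$, the Gau{\ss}-Manin connection constrains the Hodge form, with the following result.

\begin{corollary}\label{cor:introTwo}
Let $X$ be a smooth proper scheme over a field $k$ of characteristic two. Then
\[
\chi(X/k)=\sum_{i,j}(-1)^{i+j}\dim_k\H^i(X,\Omega^j_{X/k})\cdot\ang1\in\GW(k).
\]
\end{corollary}

We now describe the proof. Levine and Raksit compare motivic pushforwards with those of coherent duality, separately in Witt theory and in algebraic K-theory. Their injectivity hypothesis is needed to combine the two comparisons. We make no such comparison. Instead we use that $\KO$ is defined by a symmetric monoidal functor taking $X$ to a Poincar\'e category $\sP(X)$, namely $\Perf(X)$ together with its notion of symmetric form. Symmetric monoidal functors preserve traces, so it is enough to compute a trace among Poincar\'e categories.

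\begin{theorem}\label{thm:introDual}
For $X$ smooth and proper over $B$, the Poincar\'e category $\sP(X)$ is dualizable over $\sP(B)$. Its dual is $\Perf(X)$ with forms valued in the relative dualizing complex.
\end{theorem}

This is Theorem~\ref{thm:dual} below. The trace of the identity of $\sP(X)$ is the Hochschild complex of $X$ with a symmetric form, and the Hochschild-Kostant-Rosenberg filtration shows that it has the same class as the Hodge form. The same computation gives two further results, again over any base (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}). First, the Becker-Gottlieb transfer of $p$ acts on hermitian K-theory, in all degrees and twists, by the Gau{\ss}-Bonnet formula
\[
x\mapsto p_*\Bigl(x\cdot\bigl[\textstyle\bigoplus_j\Omega^j_{X/B}[j]\bigr]\Bigr).
\]
Second, $u$ takes the trace of any $B$-endomorphism of $X$ to an explicit form on the functions on its derived fixed locus.

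\begin{remark}
Over fields of characteristic not two, Corollary~\ref{cor:introField} also follows from Bachmann-Wickelgren \cite[Corollary 1.4]{BW} and the Gau{\ss}-Bonnet formula of \cite[Theorem 4.6.1]{DJK}. The authors of \cite{BW} anticipated that new foundations for hermitian K-theory would lift their restriction on the characteristic. In characteristic zero, Arcila-Maya, Bethea, Opie, Wickelgren and Zakharevich \cite{ABOWZ} deduced from \cite{LR} that $\chi(X/k)$ is represented by a form on the Hochschild complex; our argument runs in the opposite direction. Hoyois \cite{Hoyois} proved a fixed point formula in $\SH(B)$ for endomorphisms with smooth, nondegenerate fixed locus.

Our method is modeled on the self-duality of $\Perf(X)$ and the description of its traces by derived fixed loci \cite{BFN,BN}. The passage from motivic spectra to categories is due to Robalo \cite{Robalo}, and its hermitian version to Hoyois-Land \cite{HL}. Pushforward of forms by coherent duality appears in \cite{CH} and \cite[\S5.1]{CHN}.
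\end{remark}

\subsection*{Outline}
In \S\ref{sec:prelim} we recall Poincar\'e categories and the definition of $\KO$. In \S\ref{sec:push} we construct pushforwards of forms that are linear over the base. These are used in \S\ref{sec:dual} to prove the duality theorem and to compute traces. In \S\ref{sec:HH} we compare the Hochschild and Hodge forms, and in \S\ref{sec:GB} we prove Theorem~\ref{thm:introHodge}. The corollaries and examples are in \S\ref{sec:app}.

\section{Poincar\'e categories and motivic spectra}\label{sec:prelim}

This section collects the foundational material that we need from \cite{CDH1,CDH4,HL}.

\subsection{Preliminaries}

\begin{notation}
From now on, ``scheme'' means qcqs derived scheme and ``category'' means $\infty$-category. Fiber products and functors on sheaves are derived. We write $\D(X)$ for the category of quasi-coherent complexes on $X$, and we grade homologically. The category $\SH(B)$ depends only on the classical scheme underlying $B$ \cite{Khan}, so smooth proper $B$-schemes remain dualizable in it.
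\end{notation}

\begin{notation}
A \emph{hermitian category} is a small stable category $\sC$ with a quadratic functor $\Q$ from $\sC^\op$ to spectra. A \emph{form} on $x\in\sC$ is a point of $\Omega^\infty\Q(x)$. A \emph{hermitian functor} $(\sC,\Q)\to(\sC',\Q')$ is an exact functor $F$ with a transformation $\Q\to\Q'F^\op$. A hermitian category is \emph{Poincar\'e} if the bilinear part of $\Q$ is given by a perfect duality $D$. A hermitian functor between Poincar\'e categories is \emph{Poincar\'e} if it preserves the dualities. We always take $\sC$ idempotent complete, and complete tensor products and colimits accordingly.

Hermitian categories form a closed symmetric monoidal category $\Cath$. Poincar\'e categories and functors form a subcategory $\Catp$, whose inclusion preserves tensor products and colimits \cite[\S\S5--6]{CDH1}. So a linear hermitian functor between modules in $\Catp$ is a map of modules in $\Catp$ as soon as it preserves the dualities.

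A \emph{Poincar\'e object} is an object $P$ with a form inducing an isomorphism $P\to DP$. Equivalently, it is a map from the unit of $\Catp$. A \emph{Lagrangian} in $P$ is a map $N\to P$, with a nullhomotopy of the restricted form, such that $N\to P\to DN$ is a fiber sequence. We write $\GW$ for the Karoubi-localizing Grothendieck-Witt spectrum, a lax symmetric monoidal functor on $\Catp$ \cite{CDH4}. The group $\GW_0$ is generated by the Poincar\'e objects, subject to additivity in orthogonal sums and to
\begin{equation}\label{eq:metabolic}
[P]=\hyp(N)\quad\text{for each Lagrangian }N\to P.
\end{equation}
Here $\hyp(N)$ is the class of the hyperbolic form on $N\oplus DN$. This defines a homomorphism $\hyp:\K_0\to\GW_0$.
\end{notation}

\begin{construction}
Let $\Sym^2:\Perf(X)\to\Perf(X)$ be the derived symmetric square. It is a quadratic functor with cross effect $\otimes$, and it commutes with pullback. For $M\in\D(X)$ we put
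\[
\sP(X,M):=(\Perf(X),\Q_M),\qquad\Q_M(P):=\map(\Sym^2P,M).
\]
If $M$ is invertible, this is a Poincar\'e category with duality $\sHom(-,M)$. It is the \emph{classical} Poincar\'e structure of \cite[\S3]{HL}. We abbreviate $\sP(X):=\sP(X,\sO_X)$ and $\GW(X,M):=\GW(\sP(X,M))$.

Consider pairs $(X,M)$, where a morphism $(Y,N)\to(X,M)$ consists of $g:X\to Y$ and a map $g^*N\to M$. These form a symmetric monoidal category under external product, and $\sP$ is a lax symmetric monoidal functor from it to $\Cath$. Indeed, $\Q_M(P)=\mathrm R\Gamma(X,\Gamma^2(P^\vee)\otimes M)$, and the divided square $\Gamma^2$ is lax symmetric monoidal, naturally in $X$. This last structure is the evident one on symmetric tensors for finite free modules over polynomial rings. It extends by animation, by unique quadratic extension to perfect modules \cite[\S4.2]{CDH1}, and by descent.

Thus $\sP(B)$ is a commutative algebra in $\Catp$, and $\sP(X,M)$ is a hermitian module over it for each $B$-scheme $X$. We write $\Catp_B$ for the category of $\sP(B)$-modules in $\Catp$, and $\otimes_B$ for its tensor product.
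\end{construction}

The following K\"unneth formula underlies the construction of $\KO$ in \cite{HL}. We include a proof of the twisted version that we use.

\begin{proposition}\label{prop:Kunneth}
Let $X$ and $Y$ be $B$-schemes, and let $L\in\D(X)$ and $M\in\D(Y)$ be invertible. Then external product is an equivalence
\[
\sP(X,L)\otimes_B\sP(Y,M)\xr{\sim}\sP(X\times_BY,L\boxtimes M).
\]
In particular, $\sP(X,L)$ is an invertible $\sP(X)$-module.
\end{proposition}

\begin{proof}
Put $Z:=X\times_BY$. The functor is an equivalence of underlying categories (\cite{BFN}, \cite[\S9.4]{SAG}). Being Poincar\'e, it is an isomorphism on bilinear parts. It remains to treat the linear parts. That of $\Q_L$ is the exact functor
\[
P\mapsto\operatorname{cofib}\bigl(\map(P\otimes P,L)_{hC_2}\to\Q_L(P)\bigr),
\]
which is represented by an object $\Lin(X,L)\in\D(X)$. Linear parts commute with tensor products, left Kan extensions and colimits \cite[\S\S1.4, 5.1, 6.1]{CDH1}. So we must show that
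\begin{equation}\label{eq:lin}
\Lin(X,L)_Z\otimes_{\Lin(B,\sO)_Z}\Lin(Y,M)_Z\to\Lin(Z,L\boxtimes M)
\end{equation}
is an isomorphism, where the subscript denotes pullback to $Z$.

Let $\Phi$ be the commutative ring spectrum $\Lin(\Spec\Z,\Z)$. If $X=\Spec R$, evaluation at $P=R$ gives a multiplicative map of spectra $L\otimes_\Z\Phi\to\Lin(X,L)$. Both sides are colimit-preserving functors of the $\Z$-module $L$ and agree at $\Z$, so this map is an isomorphism. An element $r\in\pi_0R$ acts on $\Lin(X,L)$ through multiplication by $r^2$ on $L$. Hence $\Lin$ commutes with restriction to principal open subschemes of an affine scheme. The linear part of $\Q_L$ satisfies Mayer-Vietoris in $X$, so induction on finite covers shows that $\Lin$ commutes with restriction along every quasi-compact open immersion.

We may therefore assume that $X$, $Y$ and $B=\Spec R$ are affine. Then \eqref{eq:lin} is the isomorphism
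\[
(L\otimes_\Z\Phi)\otimes_{R\otimes_\Z\Phi}(M\otimes_\Z\Phi)\xr{\sim}(L\otimes_RM)\otimes_\Z\Phi.
\]
For the last assertion, take $X=Y=B$ and $M=L^{-1}$.
\end{proof}

\subsection{The spectra $\KO$ and $\KQ$}

Let $\sL(B)$ be the category of spectrum-valued Karoubi-localizing invariants on $\Catp_B$, with the usual accessibility bound left implicit. Its colimits are computed objectwise, and it is symmetric monoidal under localized Day convolution. The Yoneda embedding gives a symmetric monoidal functor
\[
h:(\Catp_B)^\op\to\sL(B),\qquad\map(h(\sC),F)\simeq F(\sC).
\]
For invertible $L\in\D(B)$, let $\GW_L\in\sL(B)$ be the invariant $\GW(-\otimes_B\sP(B,L))$.

\begin{construction}[{Hoyois-Land \cite[\S\S3, 4, 6]{HL}}]\label{con:bridge}
The symmetric monoidal functor $X\mapsto h\sP(X)$ on smooth $B$-schemes satisfies Nisnevich descent and smooth blowup excision. It takes the pointed projective line to the invertible object $h\sP(B,\sO[-1])$. By the universal property of $\MS(B)$, it extends to a symmetric monoidal left adjoint
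\[
\Pi^*:\MS(B)\to\sL(B),\qquad\Pi^*(X_+)\simeq h\sP(X).
\]
Let $\Pi_*$ be the right adjoint. One defines $\KO_L:=\Pi_*\GW_L$ and $\KO:=\KO_{\sO}$. Thus $\KO_L$ represents $X\mapsto\GW(X,L_X)$, and $\KO_{\sO[n]}\simeq\Sigma^n_{\P^1}\KO$. We write $\KQ_L\in\SH(B)$ for the $\A^1$-localization of $\KO_L$.
\end{construction}

By \cite[Theorem 1.4]{HL}, $\KQ:=\KQ_{\sO}$ is the spectrum of \cite{CHN}. If $B$ is regular noetherian of finite dimension, then $\KQ^{0,0}(B)$ is the Grothendieck-Witt group $\GW_0^{\mathrm s}(B)$ of homotopy symmetric forms, that is, of the quadratic functor $\map(P\otimes P,\sO_B)^{hC_2}$ \cite{CHN}. For affine $B$, the group $\GW_0(B)$ is the group completion of the monoid of nondegenerate symmetric forms on vector bundles \cite{HS,HL}.

Let $\sL^{\A^1}(B)\subset\sL(B)$ consist of the $F$ such that $F(\sC)\xr{\sim}F(\sC\otimes_B\sP(\A^1_B))$ for all $\sC$. This is a symmetric monoidal localization. The localization functor is
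\[
\Sing F:=|F(-\otimes_B\sP(\A^\bullet_B))|,
\]
where $\A^\bullet$ is the cosimplicial scheme of algebraic simplices. We put $\GWH:=\Sing\GW$.

\begin{lemma}\label{lem:A1}
The functor $\Sing\circ\Pi^*$ descends to a symmetric monoidal left adjoint $\SH(B)\to\sL^{\A^1}(B)$. Its right adjoint takes $\Sing\GW_L$ to $\KQ_L$.
\end{lemma}

\begin{proof}
The category $\SH(B)$ is the symmetric monoidal localization of $\MS(B)$ at $\A^1_+\to1_B$, and $\Sing\circ\Pi^*$ inverts this map. This gives the first claim, and the right adjoint is the restriction of $\Pi_*$.

The objects $\Sigma^{-n}_{\P^1}Y_+$, with $Y$ smooth of finite presentation over $B$, are compact generators of $\MS(B)$. They are stable under tensoring with $\A^1_+$, so $\A^1$-localization on $\MS(B)$ is given by $|\sHom(\A^\bullet_+,-)|$. They are taken by $\Pi^*$ to compact objects, so $\Pi_*$ preserves colimits. Finally, $\Pi_*\sHom(\Pi^*\A^n_+,F)\simeq\sHom(\A^n_+,\Pi_*F)$ by adjunction. Hence $\Pi_*\Sing F$ is the $\A^1$-localization of $\Pi_*F$.
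\end{proof}

\section{Proper pushforward of forms}\label{sec:push}

In this section we construct pushforward functors that are linear over $\sP(B)$ and compatible with base change. Both properties follow from describing pushforward as a right adjoint.

Let $\sA$ be a commutative algebra in $\Cath$. For $\sA$-modules $\sC$ and $\sD$, the $\Cath$-valued mapping object has as underlying category the category $\Fun_\sA(\sC,\sD)$ of exact linear functors. A form on such a functor is a structure of $\sA$-linear hermitian functor on it. (See \cite[\S6.2]{CDH1} when $\sA$ is the unit; the general case is a limit over the bar resolution of $\sC$.) The category of objects with a form is a right fibration
\begin{equation*}
\Fun^{\mathrm h}_\sA(\sC,\sD)\to\Fun_\sA(\sC,\sD).
\end{equation*}
These mapping categories make the $\sA$-modules into a $2$-category. Call a hermitian functor $F:(\sC,\Q)\to(\sD,\Q')$ \emph{cartesian} if $\Q\to\Q'F^\op$ is an isomorphism.

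\begin{lemma}\label{lem:adjoint}
Let $F:\sC\to\sD$ be a cartesian $\sA$-linear hermitian functor. Suppose that its underlying linear functor has a linear right adjoint $G$. Then the adjunction lifts to the $2$-category of $\sA$-modules in $\Cath$. The resulting map $\Q'(x)\to\Q(Gx)\simeq\Q'(FGx)$ is restriction along the counit.
\end{lemma}

\begin{proof}
As $F$ is cartesian, for each module $\sE$ we have
\begin{equation}\label{eq:cart}
\Fun^{\mathrm h}_\sA(\sE,\sC)\simeq\Fun^{\mathrm h}_\sA(\sE,\sD)\times_{\Fun_\sA(\sE,\sD)}\Fun_\sA(\sE,\sC).
\end{equation}
The counit $\epsilon:FG\to\id$ lifts uniquely along the right fibration to a morphism whose target is the identity hermitian functor. This makes $FG$, and hence $G$ by \eqref{eq:cart}, a linear hermitian functor, acting on forms as stated.

Let $\eta$ be the unit. Lift $F\eta$ to a morphism with target the hermitian functor $FGF$. Since $\epsilon F\circ F\eta\simeq\id$, the source of this lift is $F$ with its given structure. By \eqref{eq:cart}, $\eta$ then lifts to a morphism $\id\to GF$ of linear hermitian functors. Right fibrations are conservative, so both triangle composites are invertible. Hence the lift of $\epsilon$ is the counit of an adjunction.
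\end{proof}

\begin{construction}
Let $g:Y\to Z$ be proper and quasi-smooth, so that $g_*$ preserves perfect complexes \cite[\S6.1]{SAG}. Let $M\in\D(Y)$. The counit $g^*g_*M\to M$ gives a $\sP(Z)$-linear hermitian functor
\[
g^*:\sP(Z,g_*M)\to\sP(Y,M).
\]
It is cartesian because $g^*$ commutes with $\Sym^2$. By the projection formula, $g_*$ is a linear right adjoint of the underlying functor, so Lemma~\ref{lem:adjoint} applies. For any map $\theta:g_*M\to N$ we obtain a $\sP(Z)$-linear hermitian functor
\[
(g,\theta)_*:\sP(Y,M)\xr{g_*}\sP(Z,g_*M)\xr{\theta}\sP(Z,N).
\]
It takes a form $q:\Sym^2P\to M$ to the composite
\begin{equation}\label{eq:pushform}
\Sym^2g_*P\to g_*\Sym^2P\xr{g_*q}g_*M\xr{\theta}N,
\end{equation}
where the first map is adjoint to $\Sym^2$ of the counit $g^*g_*P\to P$. For $P=\sO_Y$, that first map is the multiplication of the algebra $g_*\sO_Y$.
\end{construction}

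Let $g^!$ denote the right adjoint of $g_*:\D(Y)\to\D(Z)$.

\begin{lemma}\label{lem:push}\leavevmode
\begin{enumerate}
\item If $M$ and $N$ are invertible and $\theta$ is adjoint to an isomorphism $M\simeq g^!N$, then $(g,\theta)_*$ is a Poincar\'e functor.
\item Let $a:Z'\to Z$ be a morphism, and let $g':Y'\to Z'$ and $b:Y'\to Y$ be the projections from $Y':=Y\times_ZZ'$. Let $\theta':g'_*b^*M\simeq a^*g_*M\to a^*N$ be the pullback of $\theta$. Then
\[
a^*\circ(g,\theta)_*\simeq(g',\theta')_*\circ b^*
\]
as $\sP(Z)$-linear hermitian functors $\sP(Y,M)\to\sP(Z',a^*N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:pushform}, the map comparing the dualities is the canonical map $g_*\sHom(P,g^!N)\to\sHom(g_*P,N)$. It is invertible by adjunction and the projection formula.

(ii) Functoriality of $\sP$ identifies the two composite pullbacks from $\sP(Z,g_*M)$ to $\sP(Y',b^*M)$, through $\sP(Y,M)$ and through $\sP(Z',g'_*b^*M)$. The mate of this identification is a morphism $a^*g_*\to g'_*b^*$ of $\sP(Z)$-linear hermitian functors. On underlying functors it is the base change isomorphism, so it is invertible. Now compose with $\theta'$.
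\end{proof}

\section{Duality and traces}\label{sec:dual}

We now prove that $\sP(X)$ is dualizable and compute its traces. The following formal lemma reduces duality to a single identity.

\begin{lemma}\label{lem:Frobenius}
Let $A$ be a commutative algebra, with unit $\iota:1\to A$, in a symmetric monoidal category with geometric realizations preserved by the tensor product. Let $W$ be an invertible $A$-module, with action $\mu$. Suppose given a map $t:W\to1$ and an $A\otimes A$-linear map $\delta:A\to W\otimes A$ such that $(t\otimes\id_A)\circ\delta\simeq\id_A$. Then
\[
\ev:=t\circ\mu:A\otimes W\to1,\qquad\coev:=\delta\circ\iota:1\to W\otimes A
\]
exhibit $W$ as the dual of $A$.
\end{lemma}

\begin{proof}
Linearity of $\delta$ over the first copy of $A$ gives
\begin{equation}\label{eq:deltalin}
\delta\simeq(\mu\otimes\id_A)\circ(\id_A\otimes\coev).
\end{equation}
Composing with $t\otimes\id_A$ yields the first triangle identity.

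The other triangle composite is $s:=(\id_W\otimes\ev)\circ(\coev\otimes\id_W)$. Tensoring $\delta$ with $W$ over the second copy of $A$ gives a map $\delta_W:W\to W\otimes W$, linear over the first copy. We have $s\simeq(\id_W\otimes t)\circ\delta_W$, so $s$ is $A$-linear. As $W$ is invertible, $s$ is multiplication by some $a:1\to A$. From $(t\otimes\id_A)\circ\coev\simeq\iota$ we get $t\circ s\simeq\ev\circ(\iota\otimes\id_W)\simeq t$. Using \eqref{eq:deltalin} once more,
\[
a\simeq(t\otimes\id_A)\circ\delta\circ a\simeq((t\circ s)\otimes\id_A)\circ\coev\simeq(t\otimes\id_A)\circ\coev\simeq\iota.
\]
Hence $s\simeq\id_W$.
\end{proof}

\begin{construction}\label{con:data}
Let $p:X\to B$ be smooth and proper. Its relative dimension $d$ is a locally constant function on $X$. Write $p_1,p_2:X\times_BX\to X$ for the projections and $\Delta$ for the diagonal, which is a quasi-smooth closed immersion. Put $\omega:=p^!\sO_B$, with counit $\theta:p_*\omega\to\sO_B$.

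By Grothendieck duality \cite[\S6.4]{SAG}, $\omega$ is a line bundle placed in degree $d$, and its formation commutes with base change. Thus the pullback $\theta_2:p_{2*}p_1^*\omega\to\sO_X$ of $\theta$ identifies $p_1^*\omega$ with $p_2^!\sO_X$. There is therefore a unique map
\begin{equation}\label{eq:kappa}
\kappa:\Delta_*\sO_X\to p_1^*\omega\quad\text{with}\quad\theta_2\circ p_{2*}(\kappa)\simeq\id_{\sO_X}.
\end{equation}
It is adjoint to the isomorphism $\sO_X\simeq\Delta^!p_2^!\sO_X$. By Lemma~\ref{lem:push}(i) we have Poincar\'e functors
\[
t:=(p,\theta)_*:\sP(X,\omega)\to\sP(B),\qquad
\delta:=(\Delta,\kappa)_*:\sP(X)\to\sP(X\times_BX,p_1^*\omega),
\]
linear over $\sP(B)$ and $\sP(X\times_BX)$ respectively.
\end{construction}

\begin{theorem}\label{thm:dual}
The object $\sP(X)\in\Catp_B$ is dualizable, with dual $\sP(X,\omega)$. The evaluation is tensor product followed by $t$. The coevaluation is given by the Poincar\'e object $\delta(\sO_X)$.
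\end{theorem}

\begin{proof}
Put $A:=\sP(X)$ and $W:=\sP(X,\omega)$. By Proposition~\ref{prop:Kunneth}, $W$ is an invertible $A$-module and $\delta$ is an $A\otimes_BA$-linear map $A\to W\otimes_BA$. By Lemma~\ref{lem:Frobenius}, it suffices to show that $(t\otimes\id_A)\circ\delta\simeq\id_A$.

The functors $t\otimes\id_A$ and $(p_2,\theta_2)_*$ from $W\otimes_BA$ to $A$ are linear over the second copy of $A$, so they are determined by their restrictions to the $\sP(B)$-module $W$. These restrictions are $p^*\circ t$ and $(p_2,\theta_2)_*\circ p_1^*$, which agree by Lemma~\ref{lem:push}(ii). Thus
\[
(t\otimes\id_A)\circ\delta\simeq(p_2,\theta_2)_*\circ(\Delta,\kappa)_*.
\]
This is an $A$-linear endomorphism of $A$, so it is determined by its value on the unit Poincar\'e object. By \eqref{eq:pushform}, that value is $p_{2*}\Delta_*\sO_X=\sO_X$ with the form $\theta_2\circ p_{2*}(\kappa)$. By \eqref{eq:kappa}, this is the unit form.
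\end{proof}

\begin{definition}
Let $x$ be a dualizable object of a symmetric monoidal category. The \emph{partial trace} of a map $m:y\otimes x\to x$ is the composite
\[
y\xr{\id\otimes\coev}y\otimes x\otimes x^\vee\xr{m\otimes\id}x\otimes x^\vee\xr{\ev}1.
\]
Applying this in the opposite category, a map $x\to y\otimes x$ has a partial trace $1\to y$. Up to homotopy, partial traces are independent of the duality data and are preserved by symmetric monoidal functors.
\end{definition}

\begin{construction}\label{con:Ef}
Let $f:X\to X$ be a $B$-morphism, with graph $\gamma_f:=(\id,f):X\to X\times_BX$. Since $p_1\gamma_f=\id$, we obtain a Poincar\'e object
\[
E_f:=\gamma_f^*\,\delta(\sO_X)\quad\text{of}\quad\sP(X,\omega).
\]
Its underlying complex $\gamma_f^*\Delta_*\sO_X$ is the structure sheaf of the derived fixed locus $X^f$, pushed forward to $X$. By \eqref{eq:pushform}, its form is multiplication followed by $\gamma_f^*\kappa$.
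\end{construction}

\begin{proposition}\label{prop:trace}
The partial trace over the second factor of $\gamma_f^*:\sP(X)\otimes_B\sP(X)\to\sP(X)$ is the functor
\[
t(-\otimes E_f):\sP(X)\to\sP(B).
\]
\end{proposition}

\begin{proof}
Keep the notation $A$ and $W$. The map $\gamma_f^*$ is $\id\otimes f^*$ followed by multiplication. By Theorem~\ref{thm:dual} and associativity of the action $\mu$, its partial trace is
\[
A\xr{\id\otimes e}A\otimes_BW\xr{\mu}W\xr{t}\sP(B),
\]
where $e$ is the composite
\[
\sP(B)\xr{\coev}W\otimes_BA\xr{\id\otimes f^*}W\otimes_BA\xr{\mu}W.
\]
The last two arrows compose to $\gamma_f^*:\sP(X\times_BX,p_1^*\omega)\to\sP(X,\omega)$. So $e$ is the Poincar\'e object $E_f$.
\end{proof}

\section{The Hochschild form and the Hodge form}\label{sec:HH}

In this section we determine the class of $E_\id$ in $\GW_0(X,\omega)$. Splitting $X$ into open and closed pieces, we may take $d$ constant. We begin with a criterion for Lagrangians that does not depend on the chosen nullhomotopy.

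\begin{lemma}\label{lem:Lag}
Let $Y$ be a scheme and let $P$ be a Poincar\'e object of $\sP(Y,L)$, with $L$ invertible. Let $N\to P$ be a map on which the form is nullhomotopic. Suppose that for every field-valued point $y$ of $Y$, the map $\pi_*(y^*N)\to\pi_*(y^*P)$ is injective and its source has half the total dimension of its target. Then $[P]=\hyp(N)$.
\end{lemma}

\begin{proof}
Choose a nullhomotopy, giving a map from $N$ to the fiber of $P\to DN$. At each $y$, the map $\pi_*(y^*P)\to\pi_*(y^*DN)$ is surjective by duality. Its kernel contains $\pi_*(y^*N)$, and equals it by counting dimensions. So our map is an isomorphism at every $y$. As the complexes are perfect, it is an isomorphism, and \eqref{eq:metabolic} applies.
\end{proof}

The complex underlying $E_\id$ is the Hochschild homology sheaf $\sH:=\Delta^*\Delta_*\sO_X$. Its form is multiplication followed by $\Delta^*\kappa:\sH\to\omega$. We use the Hochschild-Kostant-Rosenberg filtration in the following form \cite[\S6.2]{Raksit}. There is a filtered derived commutative $\sO_X$-algebra $\Fil^\bullet\sH$ with $\Fil^0\sH=\sH$, with each $\Fil^j\sH$ being $j$-connective, and with associated graded algebra
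\[
\Lambda_{X/B}:=\Sym(\Omega^1_{X/B}[1])=\bigoplus_{j=0}^d\Omega^j_{X/B}[j].
\]
It follows that $\Fil^j\sH=0$ for $j>d$ and that $\Fil^d\sH=\Omega^d_{X/B}[d]$. The filtered algebra structure supplies maps
\begin{equation}\label{eq:filmult}
\Sym^2\Fil^j\sH\to\Fil^{2j}\sH,
\end{equation}
compatible with the multiplications of $\sH$ and of $\Lambda_{X/B}$. At a field-valued point $x$, the graded pieces lie in distinct degrees. So $\pi_*(x^*\sH)$ is the exterior algebra on $x^*\Omega^1_{X/B}$, and $\pi_*(x^*\Fil^j\sH)$ is its part in degrees at least $j$.

\begin{lemma}\label{lem:Verdier}
The composite $v:\Omega^d_{X/B}[d]=\Fil^d\sH\to\sH\xr{\Delta^*\kappa}\omega$ is an isomorphism. If $B$ is a classical noetherian scheme, then
\[
\Tr:=\theta\circ p_*(v):p_*\Omega^d_{X/B}[d]\to\sO_B
\]
is the trace map of classical duality theory, up to a sign depending only on $d$.
\end{lemma}

\begin{proof}
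At a field-valued point $x$, nondegeneracy of $E_\id$ gives a perfect pairing of lines $\pi_0(x^*\sH)\otimes\pi_d(x^*\sH)\to\pi_d(x^*\omega)$. Pairing with $1$ is the map induced by $v$. Hence $v$ is an isomorphism.

For the second claim, identify $\omega$ with $\Omega^d_{X/B}[d]$ using the classical trace. That trace commutes with base change. For a section with local equations $y_1,\dots,y_d$, it takes the Koszul class of $dy_1\wedge\dots\wedge dy_d$ to a sign depending only on $d$ \cite[Chapter 3 and Appendix A]{Conrad}. Apply this to the section $\Delta$ of $p_2$, with $y_i=p_1^*x_i-p_2^*x_i$ for local \'etale coordinates $x_i$ on $X$. Resolve $\Delta_*\sO_X$ locally by the Koszul algebra on generators $e_i\mapsto y_i$. By \eqref{eq:kappa}, $\kappa$ is then, up to that sign, the map $e_1\cdots e_d\mapsto dx_1\wedge\dots\wedge dx_d$. On restriction to the diagonal, $e_i$ represents $dx_i\in\pi_1\sH$, up to a fixed sign convention. So $v$ is a sign depending only on $d$.
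\end{proof}

The isomorphism $v$ is that of Verdier \cite{Verdier}. We take $\Tr$ as our trace map over every base. Remark~\ref{rem:sign} checks that its sign is the one announced in Construction~\ref{con:intro}.

\begin{definition}
We give $\Lambda_{X/B}$ the form
\[
\Sym^2\Lambda_{X/B}\to\Lambda_{X/B}\to\Omega^d_{X/B}[d]\xr{v}\omega.
\]
As the wedge product is a perfect pairing, this is a Poincar\'e object of $\sP(X,\omega)$. The \emph{Hodge form} is the Poincar\'e object $\Hdg(X/B):=t(\Lambda_{X/B})$ of $\sP(B)$.
\end{definition}

\begin{proposition}\label{prop:HKR}
We have $[E_\id]=[\Lambda_{X/B}]$ in $\GW_0(X,\omega)$.
\end{proposition}

\begin{proof}
Let $n:=\lceil d/2\rceil$. If $d=2n$, let $(G,q)$ be the orthogonal summand $\Omega^n_{X/B}[n]$ of $\Lambda_{X/B}$. If $d$ is odd, let $G:=0$. Consider the natural map
\[
\Fil^n\sH\to E_\id\oplus(G,-q).
\]
By \eqref{eq:filmult}, the form of $E_\id$ restricts on $\Fil^n\sH$ to a composite
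\[
\Sym^2\Fil^n\sH\to\Fil^{2n}\sH\to\omega.
\]
For odd $d$ this is null, since $\Fil^{2n}\sH=0$. For even $d$ it is the pullback of $q$, since $\Fil^{2n}\sH=\gr^{2n}\sH$. In both cases the form of $E_\id\oplus(G,-q)$ is null on $\Fil^n\sH$.

At each field-valued point the map is injective on homotopy groups, and its source has total dimension $\sum_{j\ge n}\binom dj$. The target has total dimension $2^d$ for odd $d$ and $2^d+\binom dn$ for even $d$, which is twice as much. Lemma~\ref{lem:Lag} gives
\[
[E_\id]+[G,-q]=\hyp(\Fil^n\sH)=\sum_{j\ge n}\hyp(\Omega^j_{X/B}[j]).
\]
The same argument applies to $\Lambda_{X/B}$ with its split filtration, and gives the same right-hand side. Subtracting proves the claim.
\end{proof}

\begin{remark}\label{rem:explicit}
The summands of $\Hdg(X/B)$ with $j\ne d/2$ pair off hyperbolically. So
\[
[\Hdg(X/B)]=[P]+\sum_{j>d/2}(-1)^j\hyp(p_*\Omega^j_{X/B}),
\]
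where $P=p_*\Omega^n_{X/B}[n]$ if $d=2n$, and $P=0$ if $d$ is odd.

Suppose further that $B$ is classical and that the sheaves $\mathrm R^ip_*\Omega^j_{X/B}$ are locally free. A form on the connective complex $\tau_{\ge0}P$ is determined by its effect on $\pi_0$. Hence Lemma~\ref{lem:Lag} applies to $\tau_{\ge0}P\to P\oplus\pi_0P$, with the form on $\pi_0P$ negated. It also applies to the diagonal of $\pi_0P\oplus\pi_0P$ with the second form negated. Together these give
\[
[P]=[\mathrm R^np_*\Omega^n_{X/B}]+\hyp(\tau_{\ge1}P).
\]
So in this case $[\Hdg(X/B)]$ is the class of the form on $\bigoplus_{i,j}\mathrm R^ip_*\Omega^j_{X/B}[j-i]$ used in \cite{LR}.
\end{remark}

\section{Gau{\ss}-Bonnet and Lefschetz formulas}\label{sec:GB}

We now return to motivic spectra. Let $p:X\to B$ be smooth and proper, and let $f:X\to X$ be a $B$-morphism.

\begin{definition}
The \emph{transfer} $\trf(f):1_B\to X_+$ in $\SH(B)$ is the partial trace, over the second factor, of $\gamma_f:X_+\to X_+\otimes X_+$. If $X_+$ is dualizable in $\MS(B)$, the same definition applies there.
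\end{definition}

The composite of $\trf(f)$ with $p:X_+\to1_B$ is the trace $\tr(f)$, and $\trf(\id)$ is the Becker-Gottlieb transfer of $p$. For invertible $L\in\D(B)$, we write
\[
p_*:\GW_n(X,\omega\otimes p^*L)\to\GW_n(B,L)
\]
for the map obtained by applying $\GW_L$ to the coherent pushforward $t$. We use the same notation for $\GWH$.

\begin{theorem}\label{thm:main}
Let $L\in\D(B)$ be invertible and let $n\in\Z$.
\begin{enumerate}
\item The map $\trf(f)^*:\GWH_n(X,p^*L)\to\GWH_n(B,L)$ induced on $\KQ_L$-cohomology is given by
\[
\trf(f)^*(x)=p_*(x\cdot[E_f]).
\]
\item If $X_+$ is dualizable in $\MS(B)$, the same formula describes the map $\GW_n(X,p^*L)\to\GW_n(B,L)$ induced on $\KO_L$-cohomology.
\end{enumerate}
In both cases, $\trf(\id)^*(x)=p_*(x\cdot[\Lambda_{X/B}])$.
\end{theorem}

\begin{proof}
We start with (ii). By Construction~\ref{con:bridge}, $\Pi^*$ takes $\gamma_f:X_+\to X_+\otimes X_+$ to the image under $h$ of
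\[
\gamma_f^*:\sP(X)\otimes_B\sP(X)\to\sP(X).
\]
The object $X_+$ is dualizable by assumption, and $\sP(X)$ is dualizable by Theorem~\ref{thm:dual}. As $\Pi^*$ and $h$ are symmetric monoidal, we may compute the partial trace in $\sL(B)$ from either side. Proposition~\ref{prop:trace} then gives
\[
\Pi^*(\trf(f))\simeq h\bigl(t(-\otimes E_f)\bigr).
\]
Now map into $\GW_L$. By adjunction, $\trf(f)^*$ is $\GW_L$ applied to the functor $t(-\otimes E_f)$. Since $\GW$ is lax symmetric monoidal, tensoring with the Poincar\'e object $E_f$ induces multiplication by its class. This proves (ii).

For (i), repeat the argument with the functor $\SH(B)\to\sL^{\A^1}(B)$ of Lemma~\ref{lem:A1}, replacing $h$ by $\Sing\circ h$ and $\GW_L$ by $\Sing\GW_L$. Here $X_+$ is always dualizable. The last assertion follows from Proposition~\ref{prop:HKR}.
\end{proof}

\begin{corollary}\label{cor:main}
Let $r:X^f\to B$ be the derived fixed locus of $f$. Give $r_*\sO_{X^f}$ the form defined by multiplication followed by
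\[
\ell_f:=\theta\circ p_*(\gamma_f^*\kappa):r_*\sO_{X^f}\to\sO_B.
\]
This form is nondegenerate, and in $\KQ^{0,0}(B)$ we have
\[
u(\tr(f))=[r_*\sO_{X^f}],\qquad u(\chi(X/B))=[\Hdg(X/B)].
\]
If $X_+$ is dualizable in $\MS(B)$, then the traces formed there satisfy the same identities in $\GW_0(B)$.
\end{corollary}

\begin{proof}
The form in question is the Poincar\'e object $t(E_f)$. Since $u(\tr(f))=\trf(f)^*(1)$, the identities are the case $x=1$ of Theorem~\ref{thm:main}.
\end{proof}

This proves Theorem~\ref{thm:introHodge}.

\section{Applications}\label{sec:app}

\subsection{Fields}

Let $k$ be any field. Morel's isomorphism $\GW(k)\simeq\End_{\SH(k)}(1_k)$ takes $\ang a$ to the class of the automorphism $z\mapsto az$ of the pointed projective line (\cite{Morel}; for imperfect $k$ see \cite[Theorem 10.12]{BH}). Let $H=\ang1+\ang{-1}$ be the class of the hyperbolic plane. We first identify the unit map, using Corollary~\ref{cor:main} itself.

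\begin{lemma}\label{lem:unit}
The map $u:\GW(k)\to\KQ^{0,0}(\Spec k)=\GW^{\mathrm s}_0(k)$ takes each symmetric bilinear form to its own class. It is injective.
\end{lemma}

\begin{proof}
Let $a\in k^\times$ and let $f(z)=az$ on $X=\P^1_k$. The reduced projective line has Euler characteristic $\ang{-1}$ \cite{Hoyois}, so $\tr(f)=1+\ang{-a}$. The classes $\ang{-a}$ generate $\GW(k)$. So for the first claim it suffices to show that the form in Corollary~\ref{cor:main} has class $1+\ang{-a}$. For $a=1$ this holds because $\Hdg(\P^1/k)$ is a hyperbolic plane.

The map $\kappa$ lies in the one-dimensional space
\[
\mathrm{Ext}^1(\Delta_*\sO,p_1^*\Omega^1)=\H^0\bigl(\Delta,p_1^*\Omega^1(\Delta)|_\Delta\bigr).
\]
This space is spanned by the polar part $dz_1/(z_1-z_2)$, which is independent of the local coordinate. Also $\theta$ is a multiple of the sum of residues. Hence there is $c\in k^\times$ with the following property: for every endomorphism $g$ of $\P^1$ with simple rational fixed points,
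\[
\ell_g(\phi)=c\sum_{g(z)=z}\frac{\phi(z)}{1-g'(z)}.
\]
For constant $g$, base change of \eqref{eq:kappa} shows that $\ell_g$ is the identity. So $c=1$.

For $a\ne1$, the fixed points $0$ and $\infty$ of $f$ therefore give the diagonal form with entries $(1-a)^{-1}$ and $(1-a^{-1})^{-1}$. The entries sum to $1$, and their product is $-a$ times a square. So the form is isometric to $\ang1+\ang{-a}$, as required.

For injectivity, send a homotopy symmetric Poincar\'e object $P$ to its Euler characteristic and to the Witt class of $\pi_0P$. If $N\to P$ is a Lagrangian, then the image of $\pi_0N$ in $\pi_0P$ is its own orthogonal complement. So we obtain a homomorphism $\GW^{\mathrm s}_0(k)\to\Z\times\W(k)$. Its composite with $u$ is the usual injection $\GW(k)\to\Z\times\W(k)$.
\end{proof}

\begin{corollary}\label{cor:field}
Let $X$ be smooth and proper over $k$. Then $\chi(X/k)=[\Hdg(X/k)]$ in $\GW(k)$. Explicitly, suppose that $X$ has pure dimension $d$, and put $e:=\sum_{i,j}(-1)^{i+j}\dim_k\H^i(X,\Omega^j_{X/k})$.
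\begin{enumerate}
\item If $d$ is odd, then $\chi(X/k)=\frac e2\cdot H$.
\item If $d=2n$, let $b$ be the form $\Tr(xy)$ on $\H^n(X,\Omega^n_{X/k})$. Then
\[
\chi(X/k)=b+\tfrac12(e-\operatorname{rank}b)\cdot H.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Combine Corollary~\ref{cor:main}, Lemma~\ref{lem:unit} and Remark~\ref{rem:explicit}. The multiple of $H$ is determined by the rank.
\end{proof}

\begin{remark}\label{rem:sign}
On $\P^{2n}_\R$, Lemma~\ref{lem:Verdier} gives $\Tr(c_1(\sO(1))^{2n})=\pm1$. By Corollary~\ref{cor:field}, this sign is the signature of $\chi(\P^{2n}/\R)=\sum_{i=0}^{2n}\ang{-1}^i$, which is $1$. So in even dimensions $\Tr$ is normalized as in Construction~\ref{con:intro}.
\end{remark}

\subsection{Characteristic two}

\begin{proof}[Proof of Corollary~\ref{cor:introTwo}]
We may assume that $X$ has pure dimension $d$. In characteristic two we have $H=2\ang1$, so Corollary~\ref{cor:field} settles the case of odd $d$. Let $d=2n$. An element of $\GW(k)$ is determined by its rank and its Witt class, and the Witt class determines the parity of the rank. So it suffices to show that the Witt class of $b$ is a multiple of $\ang1$. By descending $X$ to a subfield, we may assume that $k$ is finitely generated over $\F_2$.

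We first pass to de Rham cohomology. The Hodge-de Rham spectral sequence $(\mathrm E_r,d_r)$ is multiplicative. The edge map $\H^d(X,\Omega^d_{X/k})\to\H^{2d}_\dR(X/k)$ is an isomorphism \cite{Stacks}. So $\Tr$, extended by zero to the other bidegrees, defines a linear form on each page and on $\H^*_\dR(X/k)$. Each of these spaces then carries the form $\Tr(xy)$, which is symmetric because there are no signs.

The form on $\mathrm E_1$ is nondegenerate and Witt equivalent to $b$. By the Leibniz rule, $d_r$ is self-adjoint. So if $\mathrm E_r$ is nondegenerate, then $\mathrm E_{r+1}=(\operatorname{im}d_r)^\perp/\operatorname{im}d_r$ is nondegenerate and Witt equivalent to $\mathrm E_r$. As $\mathrm E_\infty$ is nondegenerate, so is $\H^*_\dR(X/k)$, and its Hodge filtration satisfies $(\Fil^{n+1})^\perp=\Fil^n$. Both are therefore Witt equivalent to $\Fil^n/\Fil^{n+1}$. Thus $b$ is Witt equivalent to $\H^*_\dR(X/k)$.

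Next consider the Gau{\ss}-Manin connection \cite{KatzOda}
\[
\nabla:\H^*_\dR(X/k)\to\Omega^1_{k/\F_2}\otimes_k\H^*_\dR(X/k).
\]
It is a derivation, and it kills the classes that lift to the cohomology of $\Omega^\bullet_{X/\F_2}$. We claim that $\mathrm d\Tr(y)=\Tr(\nabla y)$ for $y\in\H^{2d}_\dR(X/k)$. This may be checked after a finite separable extension, so assume that each component of $X$ has a rational point. Then $\H^{2d}_\dR(X/k)$ is spanned by classes of rational points, and these have trace $1$. The class of a point with local parameters $z_i$ comes from the local cohomology class of
\[
\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d}.
\]
This expression is also a closed form over $\F_2$, so the class is horizontal. The claim follows.

For every $x\in\H^*_\dR(X/k)$ we now have
\[
\mathrm d\Tr(x^2)=\Tr(2x\nabla x)=0.
\]
The kernel of $\mathrm d:k\to\Omega^1_{k/\F_2}$ is $k^2$, so $\Tr(x^2)$ is a square. A nondegenerate symmetric bilinear form is the orthogonal sum of a diagonal form and an alternating form, and the latter is metabolic. Here all the diagonal entries are squares. So the Witt class is a multiple of $\ang1$.
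\end{proof}

The corollary does not extend to traces of endomorphisms: the map $z\mapsto az$ on $\P^1$ has trace $1+\ang a$, which is not an integer unless $a$ is a square.

\subsection{Two examples}

For finite \'etale $X\to B$, the Hodge form is the usual trace form on $p_*\sO_X$. This case already shows that part (ii) of Theorem~\ref{thm:introHodge} says more than part (i), and that the map $u$ cannot be omitted.

\begin{example}\label{ex:Z8}
Let $B=\Spec\Z/8$ and $X=\Spec(\Z/8)[x]/(x^2+x+1)$. Since $\SH(B)\simeq\SH(\F_2)$ and $\GW(\F_2)=\Z$, we have $\chi(X/B)=2$. But the trace form has determinant $-3$, which is not a square modulo $8$. By Theorem~\ref{thm:introHodge}(ii), $\chi^{\MS}(X/B)$ is not an integer.
\end{example}

\begin{example}\label{ex:Burnside}
Let $G=\{\pm1\}^2$, with subgroups $G_1,G_2,G_3$ of order two, and consider the $G$-sets
\[
T:=G\sqcup G/G\sqcup G/G,\qquad T':=G/G_1\sqcup G/G_2\sqcup G/G_3.
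\]
Their real permutation representations are isomorphic, hence isometric. Let $U_N:=(\A^N_\C\setminus0)^2$ and $B_N:=U_N/G$. Then the finite \'etale $B_N$-schemes $X:=U_N\times^GT$ and $X':=U_N\times^GT'$ have isometric Hodge forms.

The spaces $B_N(\C)$ approximate the classifying space $BG$. Betti realization \cite{AyoubBetti} takes $\chi(X/B_N)$ and $\chi(X'/B_N)$ to the images of $[T]$ and $[T']$ under the map from the Burnside ring of $G$ to the stable cohomotopy ring $\pi^0_s(B_N(\C))$. By the Segal conjecture \cite{Carlsson}, $\lim_N\pi^0_s(B_N(\C))$ is the completion of the Burnside ring at its augmentation ideal. The Burnside ring of a $2$-group injects into this completion. Hence $\chi(X/B_N)\ne\chi(X'/B_N)$ for large $N$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AHI} T. Annala, M. Hoyois, R. Iwasa, \emph{Algebraic cobordism and a Conner-Floyd isomorphism for algebraic K-theory}, J. Amer. Math. Soc. 38 (2025).

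\bibitem{AHI2} T. Annala, M. Hoyois, R. Iwasa, \emph{Atiyah duality for motivic spectra}, arXiv:2403.01561.

\bibitem{ABOWZ} N. Arcila-Maya, C. Bethea, M. Opie, K. Wickelgren, I. Zakharevich, \emph{Compactly supported $\A^1$-Euler characteristic and the Hochschild complex}, Topology Appl. 316 (2022).

\bibitem{Ayoub} J. Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique}, Ast\'erisque 314, 315 (2007).

\bibitem{AyoubBetti} J. Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).

\bibitem{BH} T. Bachmann, M. Hoyois, \emph{Norms in motivic homotopy theory}, Ast\'erisque 425 (2021).

\bibitem{BW} T. Bachmann, K. Wickelgren, \emph{$\A^1$-Euler classes: six functors formalisms, dualities, integrality and linear subspaces of complete intersections}, arXiv:2002.01848.

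\bibitem{BFN} D. Ben-Zvi, J. Francis, D. Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. 23 (2010).

\bibitem{BN} D. Ben-Zvi, D. Nadler, \emph{Nonlinear traces}, arXiv:1305.7175.

\bibitem{CDH1} B. Calm\`es, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus, W. Steimle, \emph{Hermitian K-theory for stable $\infty$-categories I: Foundations}, Selecta Math. 29 (2023).

\bibitem{CDH4} B. Calm\`es, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus, W. Steimle, \emph{Hermitian K-theory for stable $\infty$-categories IV: Karoubi-Grothendieck-Witt theory}, arXiv:2611.13248.

\bibitem{CHN} B. Calm\`es, Y. Harpaz, D. Nardin, \emph{A motivic spectrum representing hermitian K-theory}, arXiv:2402.15136.

\bibitem{CH} B. Calm\`es, J. Hornbostel, \emph{Push-forwards for Witt groups of schemes}, Comment. Math. Helv. 86 (2011).

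\bibitem{Carlsson} G. Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. 120 (1984).

\bibitem{CD} D.-C. Cisinski, F. D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem{Conrad} B. Conrad, \emph{Grothendieck duality and base change}, Lecture Notes in Math. 1750, Springer, 2000.

\bibitem{DJK} F. D\'eglise, F. Jin, A. Khan, \emph{Fundamental classes in motivic homotopy theory}, J. Eur. Math. Soc. 23 (2021).

\bibitem{DP} A. Dold, D. Puppe, \emph{Duality, trace, and transfer}, Proceedings of the International Conference on Geometric Topology (Warsaw, 1978), PWN, 1980.

\bibitem{HS} F. Hebestreit, W. Steimle, \emph{Stable moduli spaces of hermitian forms}, arXiv:2103.13911.

\bibitem{Hoyois} M. Hoyois, \emph{A quadratic refinement of the Grothendieck-Lefschetz-Verdier trace formula}, Algebr. Geom. Topol. 14 (2014).

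\bibitem{HL} M. Hoyois, M. Land, \emph{Grothendieck-Witt theory of derived schemes}, arXiv:2508.08905.

\bibitem{KatzOda} N. Katz, T. Oda, \emph{On the differentiation of de Rham cohomology classes with respect to parameters}, J. Math. Kyoto Univ. 8 (1968).

\bibitem{Khan} A. Khan, \emph{Motivic homotopy theory in derived algebraic geometry}, thesis, Universit\"at Duisburg-Essen, 2016.

\bibitem{LR} M. Levine, A. Raksit, \emph{Motivic Gau{\ss}-Bonnet formulas}, Algebra Number Theory 14 (2020); arXiv:1808.08385.

\bibitem{SAG} J. Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem{Morel} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.

\bibitem{Raksit} A. Raksit, \emph{Hochschild homology and the derived de Rham complex revisited}, arXiv:2007.02576.

\bibitem{Robalo} M. Robalo, \emph{K-theory and the bridge from motives to noncommutative motives}, Adv. Math. 269 (2015).

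\bibitem{Stacks} \emph{The Stacks Project}, chapter ``de Rham Cohomology'', section ``Poincar\'e duality''.

\bibitem{Verdier} J.-L. Verdier, \emph{Base change for twisted inverse image of coherent sheaves}, Algebraic Geometry (Bombay, 1968), Oxford Univ. Press, 1969.

\bibitem{Six} \emph{Grothendieck's six-functor formalism for non-$\A^1$-invariant motivic theory}, arXiv:2612.38029.

\end{thebibliography}

\end{document}
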